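\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{Dominant-Strategy Auctions for Two Items are EXP-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Loss}{\mathrm{Loss}}

\begin{document}
\maketitle

\begin{abstract}
We prove that computing the optimal revenue of a dominant-strategy auction is EXP-complete when two items are sold to independent additive bidders whose types are listed explicitly. This holds if the bidders are identically distributed, and it also holds if instead every bidder has only a constant number of types. The best previous lower bound was $\#P$-hardness. Since $\mathrm{P}\neq\mathrm{EXP}$, no polynomial-time algorithm exists, whereas the problem is solvable in polynomial time if there is only one item or if only Bayesian incentive compatibility is required. The proof has two ingredients. The first is that it is EXP-hard to fill a high-dimensional array so that every axis-parallel line satisfies a given system of linear inequalities. The second is that any such system can be encoded in the distribution of one two-item bidder.
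\end{abstract}

\section{Introduction}

Myerson's auction~\cite{Myerson} maximizes the revenue from a single item, can be computed efficiently, and makes truthful bidding a dominant strategy. For several items, an efficient algorithm is known if the last property is given up: an optimal Bayesian incentive compatible (BIC) auction for independent additive bidders can be found in time polynomial in the total number of types~\cite{AFHHM,CDW12}. The optimal dominant-strategy incentive compatible (DSIC) auction may earn less, already for two items~\cite{Yao}, and has been much harder to compute. It solves a linear program with variables for every profile of types~\cite{CS02,DFK}. This program has polynomial size when the number of bidders is fixed. For a fixed number of items it can also be compressed to polynomial size when the bidders are identically distributed and have a bounded number of types~\cite{DW12}.

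In this paper we determine the complexity of the DSIC problem with explicitly listed types. Hardness results for a single bidder, such as~\cite{DDT14}, do not apply here, because they rely on exponentially many types. The closest earlier work is by Liu, Liu and Wang~\cite{LLW}, who recently proved $\#P$-hardness for two items and many bidders, even when all values are i.i.d.\ draws from one distribution of unbounded support size. This left the problem between $\#P$ and exponential time. We show that it is EXP-complete. Two items suffice, and we may require either that the bidders be identically distributed or that each have a constant number of types. Thus, for two or more items, neither of the two assumptions behind the compression of~\cite{DW12} is enough alone. The lower bound needs no complexity assumption, so it separates DSIC from BIC auction design unconditionally.

\smallskip Our result has two limitations. The bidders are independent, but a bidder's values for the two items are correlated, as they may be in~\cite{AFHHM,CDW12}. For the subclass with i.i.d.\ values, $\#P$-hardness~\cite{LLW} remains the best bound that we know. Also, the revenue gap in our instances is exponentially small. We rule out additive error $\varepsilon$ in time polynomial in the input size and $\log(1/\varepsilon)$, but we do not rule out approximation schemes.

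The hardness comes from the dual of the linear program. A dual solution puts prices on the items at every profile of types. When one bidder's type varies and the others stay fixed, these prices must be compatible with that bidder's incentives. So the dual asks for an exponentially large array with a condition on each axis-parallel line. Section~\ref{sec:array} shows that such conditions can simulate exponential time. Section~\ref{sec:bidder} shows that a two-item bidder can impose any polyhedral condition, and Section~\ref{sec:auction} combines the two.

Several of our tools have precedents. The revenue identity in Section~\ref{sec:bidder} is a form of the flow duality of Cai, Devanur and Weinberg~\cite{CDW16}. Letting a small change of probabilities decide between nearly tied mechanisms is a device used in the hardness proof for pricing in~\cite{DDT12}. Liu, Liu and Wang~\cite{LLW} combine it with high-value types and with a stability estimate for mechanisms outside the tied family, and so do we. Our analysis of piecewise affine functions uses Maxwell's equilibrium condition for their creases~\cite{Maxwell}. That multi-item optima form a very rich class was shown by Manelli and Vincent~\cite{MV07} and by Lahr and Niemeyer~\cite{LN}, who relate them to indecomposable convex bodies.

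\section{Preliminaries}

A seller has two items and faces $n$ bidders. The type of bidder $i$ is drawn, independently of the others, from a distribution $f_i$ on a finite set $S_i$. Each type $t$ has a vector $\val(t)\in\R^2_{\ge0}$ of values for the items. All values and probabilities are rational and are listed in binary.

For each profile $t$ of reported types, an auction specifies the probabilities $x_i(t)\in[0,1]^2$ with which bidder $i$ receives the items, and her expected payment $p_i(t)$. It must satisfy $\sum_i x_i(t)\le(1,1)$. Once $t_{-i}$ is fixed, bidder $i$ faces a \emph{menu}, which assigns an option $(x(t),p(t))$ to each of her types. The menu is \emph{truthful} if for all of her types $t,t'$,
$$\val(t)\cdot x(t)-p(t)\ \ge\ \val(t)\cdot x(t')-p(t')\qquad\text{and}\qquad \val(t)\cdot x(t)-p(t)\ \ge\ 0 .$$
An auction is DSIC and ex-post individually rational exactly when all its menus are truthful. We write $\OPT$ for the largest expected revenue of such an auction.

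We use two published results.
\begin{itemize}
\item Every language in P has a public-coin interactive proof whose verifier runs in logarithmic space and polynomial time (Goldwasser, Kalai and Rothblum~\cite{GKR}).
\item Given a rational matrix $M$, one can compute in polynomial time a number $C$ with the following property. If the system $M\ell\le d'$ is solvable, then every solution of $M\ell\le d$ is within distance $C\|d-d'\|_\infty$, in the maximum norm, of one of its solutions. This is Hoffman's bound~\cite{Hoffman}, with the explicit constant of~\cite[Theorem 10.5]{Schrijver}.
\end{itemize}

\section{Complexity of Filling an Array}\label{sec:array}

We begin with a problem that involves no auctions. An \emph{array} is a function $z:[D]^n\to\R$, and we call the elements of $[D]$ \emph{labels}. A \emph{line in direction $i$} is a vector $z(\cdot,j_{-i})\in\R^D$ obtained by fixing all coordinates except the $i$-th.

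\begin{definition}[The Array Filling Problem]
The input consists of rational matrices $A^1,\dots,A^n\in[-1,1]^{m\times D}$, rational vectors $b^1,\dots,b^n\in[-1,1]^m$, and a rational $\gamma\in(0,1]$, where $n\ge2$, $D\ge3$, and the first and last columns of each matrix are zero. The \emph{violation} of an array $z$ is
$$\max_{i,\,j_{-i},\,r}\ \big(b^i_r-A^i_r\cdot z(\cdot,j_{-i})\big),$$
where $A^i_r$ is row $r$ of $A^i$. The instance is \emph{fillable} if some array with entries in $[-1,1]$ has violation at most $0$. It is \emph{unfillable} if every such array has violation at least $\gamma$.
\end{definition}

The difficulty in proving this problem hard is that all lines in one direction obey the same inequalities. An inequality cannot refer to the labels in the other coordinates. It has to learn about them from the entries on its own line.

\begin{theorem}\label{thm:array}
Let $L\in\mathrm{EXP}$. There are two polynomial-time reductions, each of which maps strings outside $L$ to fillable instances and strings in $L$ to unfillable instances. In the first, all the pairs $(A^i,b^i)$ are equal. In the second, $m$ and $D$ are bounded by a constant depending only on $L$.
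\end{theorem}

\begin{proof}
We first describe a computation by inequalities that are in force only under stated conditions on the other coordinates. We then show how to remove the conditions.

\medskip\noindent\emph{The machine.} Pad $L$ to a language in P and apply~\cite{GKR}. Simulating the verifier, with a counter for its position in the padding, gives a fixed one-tape machine of the following kind. On input $I$ it uses $n=\mathrm{poly}(|I|)$ cells, starts at cell $1$, and halts within $T=2^{\mathrm{poly}(|I|)}$ steps. In each step a prover chooses one of the \emph{moves} available for the current state and scanned letter. A move is a pair of ordinary transitions, and a fair coin decides which of the two is executed. The maximum probability of acceptance is at least $2/3$ if $I\in L$, and at most $1/3$ otherwise.

\medskip\noindent\emph{Rules.} Give cell $k$ its own set $Q_k$ of \emph{symbols}, disjoint from those of the other cells. A symbol records a tape letter and one of four modes: idle, active in some state, sending a state to a specified neighbor, or receiving a state from a specified neighbor. A \emph{configuration} is an element of $Q_1\times\dots\times Q_n$.

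A \emph{rule} $\rho$ has an owner $i$, a \emph{guard} consisting of nonempty sets $S_{\rho,k}\subseteq Q_k$ for $k\ne i$, and an inequality $\sum_{a\in Q_i}\alpha_a v(a)\ge\beta$. A function $v$ on configurations \emph{obeys} the rule if $v(\cdot,t_{-i})$ satisfies the inequality whenever $t_k\in S_{\rho,k}$ for all $k\neq i$. The rule \emph{mentions} $k$ if $S_{\rho,k}\ne Q_k$.

A \emph{step rule} has the inequality $v(a)\ge\frac12v(a')+\frac12v(a'')$, possibly with $a'=a''$. We think of it as permission to replace $a$ by a random one of $a',a''$. We use the following step rules.
\begin{enumerate}
\item An active cell may choose a move and start sending, with the new letter, state and direction given by the executed transition.
\item An idle cell may start receiving a state if a neighbor is sending that state to it.
\item A sending cell may become idle if the neighbor it sends to is receiving.
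\item A receiving cell may become active, in the received state, if the neighbor it receives from is idle.
\end{enumerate}
From the initial configuration, these rules can only be applied in this cyclic order, and each cycle simulates one step of the machine. We add the unguarded rules $v(a)\ge1$ for each accepting active symbol $a$, and $v(a)\ge0$ for each rejecting one. Finally we add a \emph{test rule}. It is owned by cell $1$, is guarded by the initial symbols of the other cells, and says $-v(a)\ge-1/2$ for the initial symbol $a$ of cell $1$.

Every rule has $\sum_a|\alpha_a|\le2$ and $|\beta|\le1$. Every cell has a constant number of symbols, owns a constant number of rules, and is mentioned by at most a constant number $d$ of rules. Put $\xi=1/(30(T+1))$. We have two facts.
\begin{itemize}
\item If $I\notin L$, some $v$ with values in $[0,1]$ obeys all rules. Indeed, let $v(t)$ be the supremum of the probability of reaching an accepting symbol from $t$ by step rules. Its value at the initial configuration is at most $1/3$.
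\item If $I\in L$, no real function $v$ obeys all rules up to additive error $\xi$. Indeed, induction along the prover's best strategy shows that the value at the initial configuration is at least $2/3-(4T+1)\xi$. This exceeds $1/2+\xi$, contradicting the test rule.
\end{itemize}

\noindent\emph{Labels and scores.} Number the rules $1,\dots,R$ and put $\Lambda=R+1$. Our labels are the symbols together with the numbers $0,1,\dots,R$, which we call \emph{probes}. In the first reduction, every coordinate has all symbols and all probes. In the second, coordinate $i$ has the symbols in $Q_i$, the probe $0$, and the probes of the rules that $i$ owns.

We will give each symbol $a$ a convex piecewise linear function $\psi_a:\R\to\R$. The \emph{score} of a list $\tau$ of $k$ symbols at a probe $\rho$ is
$$\Psi_\rho(\tau)=\max\ \sum_{l=0}^{k-1}\psi_{a_l}(l\Lambda+\rho),$$
where the maximum is over all orderings $a_0,\dots,a_{k-1}$ of $\tau$. We need easily computed integers $\Theta_0,\dots,\Theta_R$ with two properties.
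\begin{itemize}
\item[(S1)] If $n$ symbols $\tau$ occupy the $n$ coordinates, then $\Psi_0(\tau)=\Theta_0$.
\item[(S2)] Suppose that one coordinate holds a probe $\rho\ge1$ and symbols $\tau$ occupy the other $n-1$. Then $\Psi_\rho(\tau)=\Theta_\rho$ if $\tau$ \emph{meets the guard} of $\rho$, that is, consists of one symbol from each set $S_{\rho,k}$. Otherwise $\Psi_\rho(\tau)\le\Theta_\rho-1$.
\end{itemize}

For the first reduction, consider the integers $N=l\Lambda+\rho$ with $0\le l\le n-1$ and $0\le\rho\le R$. Let $\chi(a,N)=1$ if $\rho\ge1$, $l\le n-2$, and $a$ is not in the $(l+1)$-st set of the guard of $\rho$. Otherwise let $\chi(a,N)=0$. Define
$$\psi_a(\nu)=\max_N\ \big(2N\nu-N^2-\chi(a,N)\big).$$
As $2N\nu-N^2=\nu^2-(\nu-N)^2$, we have $\psi_a(N)=N^2-\chi(a,N)$ at each of these integers. So a score is $\sum_l(l\Lambda+\rho)^2$ minus the least possible number of misplaced symbols. This gives (S1) and (S2).

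For the second reduction, let $N_{\rho,k}=l\Lambda+\rho$, where $l$ counts the cells before $k$ other than the owner of $\rho$. For $a\in Q_k$ define
$$\psi_a(\nu)=(2d+1)k\nu+\sum_{\rho\text{ mentions }k}\max\big\{|\nu-N_{\rho,k}|-1,\ -\one[a\notin S_{\rho,k}]\big\}.$$
This function has a constant number of pieces. Suppose that two adjacent symbols in an ordering are in decreasing order of their cells. Swapping them gains at least $(2d+1)\Lambda$ in the linear terms and loses at most $2d\Lambda$ in the others. So every score is attained by ordering the symbols by cell. At an integer $\nu\ne N_{\rho,k}$, the term of $\rho$ does not depend on the choice of $a\in Q_k$, and at $\nu=N_{\rho,k}$ it equals $-\one[a\notin S_{\rho,k}]$. Since $N_{\rho,k}\equiv\rho \pmod\Lambda$, the score in (S1) is a constant, and the score in (S2) is a constant minus the number of symbols outside their guard sets.

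\medskip\noindent\emph{The inequalities.} Choose an integer $P\ge(n+1)\Lambda$ such that every $\psi_a$ is $P$-Lipschitz and $|\psi_a|\le P$ on $[0,(n+1)\Lambda]$. Put
$$\eta=\frac{\xi}{10P^5},\qquad \zeta=\eta^2P^3,\qquad B_0=n\Lambda+\eta\Theta_0,\qquad B_\rho=(n-1)\Lambda+\rho+\eta\Theta_\rho\quad(\rho\ge1).$$
Note that $\eta(nP+1)\le\eta P^2\le1/4$. On each line $z(\cdot)$ we impose, for the probes and symbols of its direction,
\begin{align}
z(\rho)&\ge\rho, \label{eq:source}\\
z(a)&\ge z(0)+\Lambda+\eta\,\psi_a(z(0))-\zeta, \label{eq:chain}\\
\sum_a\alpha_a\,(z(a)-B_0)&\ge\eta\beta+3P\,(z(\rho)-B_\rho)\qquad(\rho\ge1), \label{eq:rule}
\end{align}
where $\alpha,\beta$ are the coefficients of rule $\rho$. Since $\psi_a$ is convex, \eqref{eq:chain} amounts to one linear inequality for each of its pieces.

\medskip\noindent\emph{Suppose that $I\notin L$.} Let $v$ obey all rules and take values in $[0,1]$. For a tuple $t$ of $n$ labels, let $\tau(t)$ be its symbols and $\rho(t)$ its largest probe, with $\rho(t)=0$ if it has none. Its \emph{level} is $N(t)=|\tau(t)|\Lambda+\rho(t)$. If $t$ is a permutation of a configuration, let $v(t)$ be the value of that configuration, and otherwise let $v(t)=0$. Define
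$$z(t)=N(t)+\eta\,\Psi_{\rho(t)}(\tau(t))+\eta\,v(t).$$
Then $|z(t)-N(t)|\le\eta P^2\le 1/4$, and $z(t)=N(t)$ if $t$ has no symbols. So all entries lie in $[0,P]$, and \eqref{eq:source} holds.

For \eqref{eq:chain}, take a tuple of level $N$ and replace a probe $0$ by $a$. The level rises by $\Lambda$. The score rises by at least $\psi_a(N)$, because $a$ can be placed last. The term $\eta v$ does not decrease. Since $\psi_a(z(0))\le\psi_a(N)+\eta P^3$, the inequality follows.

For \eqref{eq:rule}, there are three cases according to the other $n-1$ coordinates.
\begin{enumerate}
\item One of them is a probe. Then the entry $z(\rho)$ has level at most $(n-1)\Lambda-1$, so $z(\rho)-B_\rho\le-1$. The right side is at most $-2P$, and the left side is at least $-2P$.
\item They are symbols that do not meet the guard. By (S1) the left side is $\eta\sum_a\alpha_av(a)\ge-2\eta$. By (S2) the right side is at most $\eta-3P\eta\le-2\eta$.
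\item They meet the guard. Then $z(\rho)=B_\rho$, and \eqref{eq:rule} is $\eta$ times the inequality of the rule.
\end{enumerate}

\noindent\emph{Suppose that $I\in L$.} Assume that an array $z$ violates none of the inequalities by more than $\zeta$. Fix a rule $\rho$ with owner $i$, and symbols $t_k\in S_{\rho,k}$ for $k\ne i$. Start with $\rho$ in coordinate $i$ and $0$ elsewhere. Replace the zeros by the $t_k$ one at a time, in an order $a_0,\dots,a_{n-2}$ that attains the score $\Theta_\rho$. Let $z_l$ be the entry after $l$ replacements, and put
$$z^*_l=l\Lambda+\rho+\eta\sum_{k<l}\psi_{a_k}(k\Lambda+\rho),\qquad e_l=\max\{z_l^*-z_l,0\}.$$
By \eqref{eq:source}, $e_0\le\zeta$. The map $\nu\mapsto\nu+\eta\psi_a(\nu)$ is increasing and $(1+\eta P)$-Lipschitz, and $z_l^*$ is within $\eta P^2$ of $l\Lambda+\rho$. So \eqref{eq:chain} gives $e_{l+1}\le(1+\eta P)e_l+3\zeta$. Hence $e_{n-1}\le3n(1+\eta P)^n\zeta\le3P\zeta$. Since $z^*_{n-1}=B_\rho$, inequality \eqref{eq:rule} shows that the function $v=(z-B_0)/\eta$ on configurations obeys rule $\rho$ up to error $10P^2\zeta/\eta=\xi$. This holds for every rule, which is impossible.

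\medskip It remains to normalize. Divide the entries by $P$, and scale all inequalities, together with the tolerance $\zeta$, by a common factor so that their coefficients lie in $[-1,1]$. Add trivial rows and unused labels so that all coordinates have the same $m$ and $D$ and the labels $1$ and $D$ are unused. A filling extends to unused labels by treating them as the probe $0$. All numbers have polynomial bit length.
\end{proof}

\section{Encoding Linear Inequalities in a Bidder}\label{sec:bidder}

We now build, from a system $Az\ge b$ with $m$ rows and $D$ columns, a bidder who imposes that system on the dual prices. Almost all of her probability lies on a few types that depend only on $m$ and $D$. The system is carried by additional types of very small probability.

Put $h=m+D^2$, and define
$$h_1=1,\qquad h_j=h+j\quad(2\le j\le D),\qquad W=h_{D+1}=2h_D,\qquad g_j=\frac1{h_j}-\frac1{h_{j+1}},\qquad\kappa=\frac1{8W^3}.$$
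Then $g_j\ge W^{-2}$. Types will be points of the trapezoid
$$\Omega=\{(s,w):\ 1\le w\le W,\ |s|\le w-\tfrac12\},$$
with values $\val(s,w)=(\delta+w+s,\ \delta+w-s)$ for a small $\delta>0$. We draw $s$ horizontally, call $w$ the height, and write $O=(0,0)$. The two top corners $H_\pm=(\pm(W-\frac12),W)$ are the \emph{high} types, and all other types are \emph{low}. The points $c_j=(0,h_j)$, $j\in[D]$, are the \emph{core} types. Let $f^0$ be the distribution with mass $g_j$ on $c_j$ and mass $1/(2W)$ on each high type.

Given a menu, let $a(t)$ be the sum of the two entries of $x(t)$, and let $y(t)$ be the first entry minus the second. The \emph{excess} of the menu under a distribution $f$ is the number $X$ defined by
\begin{equation}\label{eq:excess}
\sum_t f(t)p(t)=\sum_{t\text{ high}}f(t)\,\val(t)\cdot x(t)+\delta\sum_{t\text{ low}}f(t)a(t)+\delta X .
\end{equation}
For a vector $\theta\ge0$ we write $|\theta|=\sum_r\theta_r$.

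\begin{theorem}\label{thm:bidder}
Let $A\in[-1,1]^{m\times D}$, $b\in[-1,1]^m$ and $\epsilon\in(0,\frac12)$ be rational, where $D\ge3$ and the first and last columns of $A$ are zero. In polynomial time one can compute a set $S\subset\Omega$ of $O(m^2D^2)$ types, including the core and high types, and a rational $\delta_0\in(0,\frac12]$. For any rational $\delta\in(0,\delta_0]$ one can then compute in polynomial time a distribution $f$ on $S$, with $f(H_\pm)=1/(2W)$ and $\|f-f^0\|_1\le3\epsilon$, that has the following properties.
\begin{enumerate}
\item[(i)] If $z\in[-1,1]^D$ and $Az\ge b$, then every truthful menu has $X\le\sum_jg_jz_j\,y(c_j)$.
\item[(ii)] Let $\theta\in\R^m_{\ge0}$ and $a_1,\dots,a_D$ satisfy $a_1\ge|\theta|$, $a_j-a_{j-1}\ge|\theta|$ for $j\ge2$, and $a_D+|\theta|\le2$. Then some truthful menu gives both items to the high types and has
$$a(c_j)=a_j,\qquad g_j\,y(c_j)=\kappa\sum_r\theta_rA_{rj},\qquad X=\kappa\sum_r\theta_rb_r .$$
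\end{enumerate}
\end{theorem}

\begin{proof}
A truthful menu corresponds to a convex utility function on the plane. We draw one convex function for each row of $A$, in such a way that their creases cross without interacting. We then choose $f$ so that any menu that is not a combination of these functions, as far as the core types can tell, loses revenue.

\medskip\noindent\emph{The functions.} Put $y_{rj}=\kappa A_{rj}/g_j$. Then $|y_{rj}|\le1/(8W)$ and $y_{r1}=y_{rD}=0$. Let $U_j(w)=\sum_{k=2}^j(w-h_k)$ and $U=\max_jU_j$. For $r\in[m]$ and $j\in[D]$ define
$$\lambda_{rj}(s,w)=U_j(w)+y_{rj}s,\qquad u_r=\max\{s-r,\ \lambda_{r1},\dots,\lambda_{rD}\},\qquad e_j=\max\{w-h_j,0\}.$$
A \emph{crease} of one of the functions $u_r,e_j$ is a segment in $\Omega$ along which two of its pieces meet. The function $e_1$ is affine on $\Omega$ and has none. The creases of $u_r$ form a comb, as the following facts show.
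\begin{itemize}
\item[(G1)] For $j\ge2$, call the lines $\lambda_{rj}=\lambda_{r,j-1}$ and $w=h_j$ \emph{rung lines}. They pass through $c_j$ with slope at most $1/(4W)$ in absolute value, so in $\Omega$ they stay within $1/4$ of height $h_j$. Hence distinct rung lines meet in $\Omega$ only on the axis $s=0$. Also, among $\lambda_{r1},\dots,\lambda_{rD}$, the function $\lambda_{rj}$ is the largest between the rung lines of $u_r$ through $c_j$ and $c_{j+1}$ (below the first of them for $j=1$, and above the last for $j=D$).
\item[(G2)] Every crease that is not on a rung line lies on some \emph{spine} $s-r=\max_j\lambda_{rj}$. On spine $r$ we have $|s-r-U(w)|\le1/8$. So the spines are disjoint and lie in $s>0$. Each has at most one point at each height, and $u_r=s-r$ to the right of spine $r$.
\item[(G3)] No crease touches the bottom or the top side of $\Omega$. On the bottom side, the unique largest piece of $u_r$ is $\lambda_{r1}=0$. On the top side it is $\lambda_{rD}=U_D$, because $U_D(W)\ge(D-1)(W-h_D)\ge W$.
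\item[(G4)] Every crease lies on a line that has $O$ and $c_1$ strictly on the same side. The rung lines pass above both points. For the lines $s-r=\lambda_{rj}$, note that at both points $s-r=-r$ and $\lambda_{r1}=0$, while $\lambda_{rj}\le1-h_2<-m$ for $j\ge2$.
\end{itemize}

The \emph{cells} are the maximal regions of $\Omega$ on which $\sum_ru_r+\sum_je_j$ is affine. They are convex polygons that meet side to side, and each $u_r$ and $e_j$ is affine on each of them. An \emph{edge} is a common side of two cells. Let $S$ consist of the vertices of the cells, the midpoints of the edges, and the core types. The creases lie on $O(mD)$ known lines, so $|S|=O(m^2D^2)$ and $S$ can be computed in polynomial time.

By (G3), every low type $t$ has height less than $W$. The ray from $O$ through $t$ therefore continues into the interior of $\Omega$. By (G4) it does not follow an edge, so just beyond $t$ it is in the interior of a unique cell $C(t)$, which contains $t$. The bottom side of $\Omega$ lies in $C(c_1)$ and the top side lies in $C(c_D)$. Moreover $c_{j+1}\in C(c_j)$ for $j<D$.

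\medskip\noindent\emph{Two random walks.} We define two Markov chains on $S\cup\{O\}$ that stop at $O$ and at the high types. Both are martingales in the plane. From a low type $t$, both move to $O$ with positive probability, and otherwise to a point of $S\cap C(t)$.
\begin{itemize}
\item Walk $0$ starts at $c_1$. For $j<D$ it moves from $c_j$ to $c_{j+1}$ with probability $h_j/h_{j+1}$. From $c_D$ it moves to each high type with probability $h_D/(2W)$. With the remaining probability it moves to $O$.
\item Walk $1$ starts at a uniformly random bottom corner of $\Omega$. For each low type $t$, choose a rational $\sigma>1$ such that $\sigma t$ is in the interior of $C(t)$. Write $\sigma t$ as a convex combination of all the points of $S\cap C(t)$, with positive rational weights. From $t$, the walk moves according to these weights with probability $1/\sigma$, and otherwise it moves to $O$.
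\end{itemize}

\begin{claim}\label{cl:reach}
Walk $1$ visits every type with positive probability, and every cell equals $C(t)$ for some low type $t$.
\end{claim}

Call a cell \emph{reached} if it equals $C(t)$ for a low type $t$ visited with positive probability. All types in a reached cell are visited with positive probability, so it suffices to show that every cell is reached. The cell $C(c_1)$ is reached at the start. Join $c_1$ to the interior of any other cell by a segment that avoids all vertices. Suppose that this segment crosses an edge from a reached cell $C'$ into a cell $C''$. Then $c_1$ is on the $C'$ side of the edge's line, and by (G4) so is $O$. So the midpoint $t$ of the edge lies in $C'$ and has $C(t)=C''$. Thus $C''$ is reached, and the claim follows by induction along the segment.

\medskip For walk $k$, let $\pi^k$ be the transition probabilities, and let $G^k(t)$ be the expected number of visits to a low type $t$. For low $t$ put $f^k(t)=G^k(t)\pi^k(t,O)$, the probability that the last step goes from $t$ to $O$. For high $t$ let $f^k(t)$ be the probability of stopping at $t$. These are probability distributions on $S$, and they are computed by solving linear equations. Both walks start with mean $(0,1)$, so the martingale property gives $f^k(H_\pm)=1/(2W)$. The distribution $f^0$ is the one defined before the theorem, and $f^1$ is positive on $S$ by Claim~\ref{cl:reach}.

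\medskip\noindent\emph{The distribution and its revenue.} Let $w_j=h+j+\frac12$ for $j\in[D]$. No rung line reaches these heights in $\Omega$, and at height $w_1$ spine $r$ has $s=r$. For $r=0,\dots,m$, use Claim~\ref{cl:reach} to pick a low type $t_r$ such that $C(t_r)$ contains $(r+\frac12,w_1)$. With $\one_t$ denoting the unit mass at $t$, define
$$f=(1-\epsilon)f^0+\epsilon f^1+\delta\kappa\sum_{r=1}^m\frac{b_r}{r}\,(\one_{t_r}-\one_{t_{r-1}}).$$
We require $\delta_0\le\frac\epsilon4\min_tf^1(t)$. Then $f$ is a positive distribution and $\|f-f^0\|_1\le2\epsilon+2m\delta\kappa\le3\epsilon$.

The utility of the point $(s,w)$ for the option of type $t$ is the affine function
$$\ell_t(s,w)=a(t)\,w+y(t)\,s+\ell_t(O),\qquad\text{where }\ \ell_t(O)=\delta a(t)-p(t).$$
Put $u(t)=\ell_t(t)$. The menu is truthful exactly when $u(q)\ge\ell_t(q)$ and $u(q)\ge0$ for all $t,q\in S$. We call any family $\ell=(\ell_t)_{t\in S}$ of affine functions with these properties \emph{admissible}, whether or not its slopes come from probabilities. For such a family, the quantity
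$$\Loss^k(\ell)=\E[u(\text{start of walk }k)]+\sum_{t\text{ low}}\ \sum_{q\in S}G^k(t)\,\pi^k(t,q)\,\big(u(q)-\ell_t(q)\big)$$
is a sum of nonnegative terms. By the martingale property,
$$u(t)=\pi^k(t,O)\,\ell_t(O)+\sum_{q\in S}\pi^k(t,q)\,\ell_t(q).$$
Multiply this by $G^k(t)$ and sum over the low types. The sum $\sum_tG^k(t)\pi^k(t,q)$ equals $f^k(q)$ if $q$ is high, and equals $G^k(q)$ minus the probability of starting at $q$ if $q$ is low. We obtain
$$-\sum_{t\text{ low}}f^k(t)\,\ell_t(O)=\sum_{t\text{ high}}f^k(t)\,u(t)-\Loss^k(\ell).$$
By \eqref{eq:excess}, $\delta X=-\sum_{t\text{ low}}f(t)\ell_t(O)-\sum_{t\text{ high}}f(t)u(t)$. Therefore
\begin{equation}\label{eq:identity}
\delta X=\delta\,\Gamma(\ell)-(1-\epsilon)\,\Loss^0(\ell)-\epsilon\,\Loss^1(\ell),\qquad
\Gamma(\ell)=\kappa\sum_{r=1}^m\frac{b_r}r\big(\ell_{t_{r-1}}(O)-\ell_{t_r}(O)\big).
\end{equation}

\begin{claim}\label{cl:rigid}
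If $\ell$ is admissible and $\Loss^1(\ell)=0$, then there is a $\theta\in\R^m_{\ge0}$ such that $\Gamma(\ell)=\kappa\sum_r\theta_rb_r$ and $y(c_j)=\sum_r\theta_ry_{rj}$ for all $j$.
\end{claim}

By Claim~\ref{cl:reach}, zero loss means that $u$ vanishes at the bottom corners and that $\ell_t=u$ on $S\cap C(t)$ for every low $t$. So all types with $C(t)=C$ have the same function $\ell_C$, and the functions of two adjacent cells agree on their common edge. We call their difference the \emph{jump} across the edge.

The rectangle $[0,h]\times[w_1,w_D]$ lies in the interior of $\Omega$. Since $U(w_D)=(D-1)^2/2$, fact (G2) shows that each spine runs through it from bottom to top without touching its vertical sides. Consider an edge on spine $r$. The jump of $u_r$ across it, from left to right, is $J=s-r-\lambda_{rj}$ for some $j$. The jump of $\ell$ also vanishes on the edge, so it is a multiple of $J$. The multiplier is nonnegative by admissibility.

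We show that this multiplier is constant along the part of spine $r$ in the rectangle. Let two consecutive edges meet at $q$, with jumps $J',J''$ of $u_r$ and multipliers $\theta',\theta''$. By (G1) and (G2), all other edges at $q$ lie on a single rung line. The jumps around $q$ sum to zero, and those across the rung line vanish on it. Hence $\theta'J'=\theta''J''$ on that line. The same argument applied to $u_r$ gives $J'=J''$ there. Finally $J'$ is not constant on the line, since its derivative with respect to $s$ along the line is at least $1-\frac18-\frac D{4W}>0$. So $\theta'=\theta''$. Call the common multiplier $\theta_r$.

At height $w_1$ we get $\ell_{t_r}-\ell_{t_{r-1}}=\theta_r(s-r)$, which gives the formula for $\Gamma$. Next, move horizontally from $(0,w_j)$, which is interior to $C(c_j)$, to $(h,w_j)$. We cross each spine once and no other crease. So the $s$-slope of $\ell$ at $(h,w_j)$ is
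$$y(c_j)+\sum_r\theta_r(1-y_{rj}).$$
The right side of the rectangle meets only horizontal creases, and crossing these does not change the $s$-slope. So the displayed quantity is the same for all $j$. For $j=1$ it equals $|\theta|$, because $y_{r1}=0$ and because $\ell_{c_1}$ vanishes at both bottom corners. This proves the claim.

\medskip\noindent\emph{Proof of (i).} Regard $\ell$ as a vector with coordinates $a(t),y(t),\ell_t(O)$. In these coordinates, neither admissibility nor the linear function $\Loss^1$ depends on $\delta$. Apply Hoffman's bound to the admissibility constraints together with an upper bound on $\Loss^1$. It gives a number $C$ such that every admissible $\ell$ is within distance $C\cdot\Loss^1(\ell)$ of an admissible family with $\Loss^1=0$. Our second and last requirement on $\delta_0$ is $\delta_0\le\epsilon/(2C)$.

Let $\Phi(\ell)=\Gamma(\ell)-\sum_jg_jz_jy(c_j)$. This is a linear function whose coefficients have absolute sum at most $2m\kappa+1\le2$. On an admissible family with $\Loss^1=0$, Claim~\ref{cl:rigid} gives $\Phi=\kappa\sum_r\theta_r(b_r-A_r\cdot z)\le0$. So every admissible $\ell$ has $\delta\Phi(\ell)\le2\delta C\,\Loss^1(\ell)\le\epsilon\,\Loss^1(\ell)$. Together with \eqref{eq:identity}, this proves (i).

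\medskip\noindent\emph{Proof of (ii).} Put $\mu_1=a_1$ and $\mu_j=a_j-a_{j-1}-|\theta|\ge0$ for $j\ge2$. The function
$$u=\sum_j\mu_je_j+\sum_r\theta_ru_r$$
is convex, nonnegative, affine on every cell, and zero on the bottom side. For a low type $t$, let $\ell_t$ be the piece of $u$ on $C(t)$. Its $w$-slope lies in $[a_1,a_D]$ and its $s$-slope lies in $[-|\theta|,|\theta|]$. So the two entries $(a(t)\pm y(t))/2$ of $x(t)$ lie in $[0,1]$. On $C(c_j)$ we have $u_r=\lambda_{rj}$, which gives the stated values of $a(c_j)$ and $y(c_j)$.

The piece of $u$ on $C(c_D)$ has $s$-slope $0$ and $w$-slope $a_D\le2$. Give both high types the function $u(H_+)+2(w-W)$, which allocates both items. It equals $u$ on the top side and is at most $u$ on $\Omega$. So the menu is truthful and both losses vanish. Since $\ell_{t_r}-\ell_{t_{r-1}}=\theta_r(s-r)$, identity \eqref{eq:identity} gives $X=\kappa\sum_r\theta_rb_r$.
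\end{proof}

\section{Complexity of Two-Item Auctions}\label{sec:auction}

We now let $n$ such bidders compete. A filling of the array will serve as a system of prices that bounds the revenue of every auction. If there is no filling, linear programming duality will supply an auction that earns more.

\begin{definition}[The Two-Item Auction Problem]
Given the explicitly listed distributions of $n$ independent additive bidders for two items, and a rational number $R$, decide whether $\OPT\ge R$.
\end{definition}

\begin{theorem}\label{thm:main}
The Two-Item Auction problem is EXP-complete under polynomial-time many-one reductions. It remains so under either one of the following restrictions:
\begin{enumerate}
\item[(a)] all bidders have the same distribution;
\item[(b)] every bidder has at most $K$ types, where $K$ is an absolute constant.
\end{enumerate}
In both cases it is also EXP-hard to approximate $\OPT$ within an additive error that is given in binary as part of the input.
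\end{theorem}

\begin{proof}
The definition of $\OPT$ is a linear program of exponential size, so the problem is in EXP.

For hardness, apply Theorem~\ref{thm:array} to a fixed EXP-complete language, and take the resulting instance of Array Filling. Let $W$, $g_j$ and $\kappa$ be as in Section~\ref{sec:bidder}, and put
$$\bar\theta=\frac1{4nD},\qquad\tau=\bar\theta\,W^{-2n},\qquad\epsilon=\frac{\tau\kappa\gamma}{20n}.$$
Build bidder $i$ from $(A^i,b^i)$ by Theorem~\ref{thm:bidder}, using for all bidders the smallest of their numbers $\delta_0$ as $\delta$. The first reduction of Theorem~\ref{thm:array} yields identical bidders. The second yields bidders with a bounded number of types.

For a profile $t$, let $\omega(t)=2\delta$ if all bidders are low. Otherwise let $\omega(t)$ be the sum, over the two items, of the largest value of a high bidder for the item. A high bidder values one item at $\delta+2W-\frac12$ and the other at $\delta+\frac12$. So
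$$R_0:=\E[\omega(t)]=2\delta+(4W-2)\Big(1-\big(1-\tfrac1{2W}\big)^n\Big)+1-\big(1-\tfrac1W\big)^n .$$
We will show that
\begin{equation}\label{eq:gap}
\OPT\le R_0+3n\epsilon\delta\ \text{ if the instance is fillable},\qquad \OPT\ge R_0+11n\epsilon\delta\ \text{ if it is unfillable}.
\end{equation}
All these numbers have polynomial bit length, so the theorem follows with $R=R_0+7n\epsilon\delta$.

\medskip\noindent\emph{Fillable instances.} Let $z$ have entries in $[-1,1]$ and violation at most $0$. Extend it to all profiles by reading the core type $c_j$ as label $j$ and every other type as label $1$. Define
$$\varphi_i(t)=\begin{cases}\delta\,\big(1+z(t),\ 1-z(t)\big)&\text{if $t_i$ is low},\\ \val(t_i)&\text{if $t_i$ is high}.\end{cases}$$
Take any auction with truthful menus, and fix $i$ and $t_{-i}$. The vector $(z(c_j,t_{-i}))_j$ is a line in direction $i$, so Theorem~\ref{thm:bidder}(i) applies to it. Since $\|f_i-f^0\|_1\le3\epsilon$ and $|z|,|y|\le1$, the excess of the menu is at most $\sum_{t_i\text{ low}}f_i(t_i)\,z(t)\,y(t_i)+3\epsilon$. For a low type we have $\varphi_i\cdot x_i=\delta(a+zy)$. So \eqref{eq:excess} gives
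$$\sum_{t_i}f_i(t_i)\,p_i(t)\le\sum_{t_i}f_i(t_i)\,\varphi_i(t)\cdot x_i(t)+3\epsilon\delta .$$

We claim that $\sum_i\varphi_i(t)\cdot x_i(t)\le\omega(t)$ at every profile. If all bidders are low, the vectors $\varphi_i(t)$ are equal and nonnegative, and their two entries sum to $2\delta$. Otherwise, each entry of a high bidder is at least $\delta+\frac12\ge2\delta$, and so is at least the corresponding entry of every low bidder. In both cases the claim follows from $\sum_ix_i(t)\le(1,1)$. Averaging over $t_{-i}$ and summing over $i$ gives the first half of \eqref{eq:gap}.

\medskip\noindent\emph{Unfillable instances.} By the minimax theorem there is a probability distribution $\vartheta$ on triples $(i,j_{-i},r)$ such that the expectation of $b^i_r-A^i_r\cdot z(\cdot,j_{-i})$ is at least $\gamma$ for every array $z$ with entries in $[-1,1]$. For $j\in[D]^n$ put $Y(j)=\sum_{i,r}\vartheta(i,j_{-i},r)A^i_{rj_i}$. Taking $z(j)$ to be the sign of $Y(j)$ gives
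\begin{equation}\label{eq:farkas}
\sum_{i,j_{-i},r}\vartheta(i,j_{-i},r)\,b^i_r-\sum_j|Y(j)|\ \ge\ \gamma .
\end{equation}
Write $g(j)=\prod_kg_{j_k}$ and $g(j_{-i})=\prod_{k\ne i}g_{j_k}$, and let $j_{n+1}$ mean $j_1$. Define
\begin{align*}
\theta_r(i,j_{-i})&=\frac{\tau\,\vartheta(i,j_{-i},r)}{g(j_{-i})}, &
y_i(j)&=\frac{\kappa}{g_{j_i}}\sum_r\theta_r(i,j_{-i})A^i_{rj_i},\\
\Delta(j)&=\Big|\sum_iy_i(j)\Big|=\frac{\tau\kappa|Y(j)|}{g(j)}, &
a_i(j)&=\frac{2-\Delta(j)}n+\frac{j_i-j_{i+1}}{nD}.
\end{align*}
Then $|\theta(i,j_{-i})|\le\bar\theta$ and $\Delta(j)\le n\bar\theta$. It follows that $1/n\le a_i(j)\le3/n-\bar\theta$, and that $a_i(j)$ rises by at least $1/(nD)-\bar\theta\ge\bar\theta$ when $j_i$ rises by one. So $\theta(i,j_{-i})$ and $a_i(\cdot,j_{-i})$ satisfy the hypotheses of Theorem~\ref{thm:bidder}(ii).

We define an auction by choosing the menu of bidder $i$ according to her opponents' reports.
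\begin{enumerate}
\item If they are all core types, with labels $j_{-i}$, use the menu of Theorem~\ref{thm:bidder}(ii) for $\theta(i,j_{-i})$ and $a_i(\cdot,j_{-i})$.
\item If they are all low but not all core, give the low types nothing, charge them nothing, and sell both items to the high types at full value.
\item If some opponent is high, give the low types nothing and charge them nothing. A high type receives each item for which her value is the largest among the high bidders, with ties going to the smaller index, and pays her value for what she receives.
\end{enumerate}
The menus of the last two kinds have excess $0$, and they are truthful. To see this for the third kind, note that a high type who wins the item she values less also wins the other one. So in both kinds, every nonempty bundle on offer is priced at the largest value that any type has for it, and truthful reporting gives utility $0$.

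The auction is also feasible. At a profile with a high bidder, the low bidders get nothing and each item goes to one high bidder. At a profile of low types that are not all core, at most one bidder gets anything. At a core profile $j$ we have $\sum_ia_i(j)=2-\Delta(j)$, so the two items are allocated with total probabilities $\frac12\big(2-\Delta(j)\pm\sum_iy_i(j)\big)\le1$.

Let $X_i(t_{-i})$ be the excess of the menu that bidder $i$ faces, and let $a_i(t)$ be the expected number of items that she receives. At every profile with a high bidder, the high bidders receive total value $\omega(t)$. Summing \eqref{eq:excess} over all menus therefore shows that the revenue is $R_0+\delta\,\E[Z(t)]$, where
$$Z(t)=\one[\text{all bidders are low}]\Big(\sum_ia_i(t)-2\Big)+\sum_iX_i(t_{-i}).$$
We have $|Z|\le2+n\kappa\bar\theta\le3$. If all types were drawn from $f^0$, the expectation of $Z$ would be
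$$-\sum_jg(j)\Delta(j)+\kappa\sum_{i,j_{-i},r}g(j_{-i})\,\theta_r(i,j_{-i})\,b^i_r\ \ge\ \tau\kappa\gamma=20n\epsilon,$$
by \eqref{eq:farkas}. The true distribution of profiles is within $3n\epsilon$ of this one in the $1$-norm. Hence $\E[Z]\ge11n\epsilon$, which is the second half of \eqref{eq:gap}.
\end{proof}

\begin{remark}
By the time hierarchy theorem, Theorem~\ref{thm:main} implies that for some $c>0$ no algorithm computes $\OPT$ in time $O(2^{N^c})$ on inputs of length $N$. In particular, there is no efficiently constructible linear program of polynomial size for the DSIC revenue, in contrast with the BIC revenue~\cite{AFHHM,CDW12}. Adding worthless items extends the theorem to every fixed number of items above two.
\end{remark}

\begin{remark}
The optimal auctions themselves are unlikely to have short descriptions. Suppose that for every instance of length $N$ and every $k$, some auction with truthful menus and revenue at least $\OPT-2^{-k}$ could be run by a randomized circuit of size polynomial in $N+k$. A polynomial-space algorithm could enumerate these circuits, check each on all profiles, and compute its revenue. By \eqref{eq:gap}, this would give $\mathrm{PSPACE}=\mathrm{EXP}$.
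\end{remark}

\section{Future Work}

The distributions of Theorem~\ref{thm:bidder} place types exactly on slanted creases, and so they correlate a bidder's two values. It is natural to ask whether the two-item problem stays EXP-complete when these values are independent, or even i.i.d.\ as in~\cite{LLW}. A version of Theorem~\ref{thm:bidder} for product distributions would be the main step, since Theorem~\ref{thm:array} does not involve values at all.

For the same reason, Theorem~\ref{thm:array} may apply to other settings in which incentive constraints must hold at every profile. Two items with unit-demand bidders, and a single item with private budgets or interdependent values, are candidates. Finally, our argument gives no lower bound for approximating the two-item revenue within an inverse polynomial error.

\end{document}
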